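# Fourier's law and the hydrodynamic limit for disordered harmonic crystals with conservative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a harmonic crystal in any dimension with stationary ergodic masses, springs and pinning, perturbed by velocity flips. For almost every realization of the disorder, we prove that the stationary state between two heat baths obeys Fourier's law. The conductivity is independent of the boundary conditions and equals the Green–Kubo value, as conjectured by Dhar, Venkateshan and Lebowitz. The same holds with self-consistent reservoirs. We also prove the diffusive hydrodynamic limit in probability, for pinned and unpinned crystals, with no moment or entropy assumption on the initial data. Finally, we prove the hydrodynamic limit conjectured by Erignoux and Simon for their disordered chain.

## 1. Introduction

### 1.1 The model

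Let the law of the environment $\omega$ be invariant and ergodic under an action $(\tau_x)$ of $\mathbb Z^d$. The masses $m_x$, flip rates $\gamma_x$ and spring constants $k_{x,i}$ lie in $[1/K,K]$, and the pinning constants $\nu_x$ lie in $[0,K]$. All are stationary: $m_x(\omega)=m_0(\tau_x\omega)$, and so on. We write $\mathbf E$ for the average over $\omega$, and $\mathbb E$ for expectations at fixed $\omega$.

Let $\Lambda=\{1,\dots,N\}^d$ with $N\ge3$. The bond $b=(x,i)$ joins $x$ to $y=x+\hat e_i$, and $(\nabla f)_b=f_y-f_x$. For displacements $q_x$ and velocities $v_x$, the local energy and the energy current are
$$e_x=\tfrac12m_xv_x^2+\tfrac12\nu_xq_x^2+\tfrac14\sum_{b\ni x}k_b(\nabla q)_b^2,\qquad j_b=-\tfrac12k_b(\nabla q)_b(v_x+v_y).$$
The system follows the Hamiltonian flow of $\sum e_x$, and each $v_x$ changes sign at rate $\gamma_x$. If no site is pinned, $q$ is taken modulo constants. We use two geometries.

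* **Torus.** All directions are periodic.
* **Slab.** Only directions $2,\dots,d$ are periodic. Each site of $\partial=\{x:x_1=1\text{ or }N\}$ has a Langevin bath, which adds $-2\beta_xv_x\,dt+(4\beta_xT^\partial_x/m_x)^{1/2}dW_x$ to $dv_x$. Here $T^\partial=T_L$ on the left face and $T^\partial=T_R$ on the right. On $\partial$ we allow arbitrary couplings $\beta_x\in[1/K,K]$, flip rates $\gamma'_x\in[0,K]$ and pinning constants in $[0,K]$. This covers both free and fixed ends.

In the *self-consistent* version of the slab, the flips at each site are replaced by a Langevin bath whose coupling equals the flip rate. Its temperature is required to equal $\mathbb E\,m_xv_x^2$ in the stationary state.

We identify functions on $\Lambda$ with step functions on the unit cube, and bond fields with $\mathbb R^d$-valued step functions. Continuous functions are sampled at $x/N$.

### 1.2 Previous results

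Rich and Visscher [RV] introduced the disordered self-consistent chain in 1975. Bonetto, Lebowitz and Lukkarinen [BLL] proved Fourier's law for the *ordered* self-consistent crystal. With disorder, the rigorous large-scale results known to me concern equilibrium.

* Bernardin [B] proved finite positive bounds on the Green–Kubo conductivity for a related noise.
* Dhar, Venkateshan and Lebowitz [DVL] obtained such bounds for flips, and showed that flips and self-consistent reservoirs give the same stationary second moments. They conjectured that the stationary conductivity is independent of the boundary conditions and equals the Green–Kubo value [DVL, §§III–IV].
* Bernardin and Huveneers [BH] proved that, for a chain with i.i.d. pinning, the Green–Kubo conductivity exists and is of order $\gamma$ as $\gamma\to0$.
* Erignoux and Simon [ES] proved that equilibrium energy fluctuations are diffusive in a simplified chain with flips and exchanges. They conjectured the corresponding hydrodynamic limit [ES, §1].

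Without disorder, the hydrodynamics of the unpinned chain was studied in [S] and, at the level of expectations, in [KOS1]. Komorowski, Olla and Simon [KOS2] recently proved a law of large numbers for the time-integrated energy profile of the ordered pinned chain, under a fourth-moment bound on the initial data. They leave the unpinned case open.

### 1.3 Results

On the torus, put $\mathcal J_i=\sum_xj_{(x,i)}$ and start from the Gibbs measure at temperature 1. Define
$$\kappa_N(z)_{il}=N^{-d}\int_0^\infty e^{-zt}\,\mathbb E[\mathcal J_i(t)\mathcal J_l(0)]\,dt .$$
All four theorems hold for almost every $\omega$. The first identifies the coefficient appearing in the next two.

**Theorem 1 (Green–Kubo formula).** There is a deterministic, symmetric, positive definite matrix $\kappa$ such that $\lim_{z\downarrow0}\limsup_{N\to\infty}|\kappa_N(z)-\kappa|=0$.

**Theorem 2 (Fourier's law).** In the slab, with flips or with self-consistent reservoirs, stationary states with finite second moments exist, and these moments are unique. The mean current $Q_N$ through a cross-section satisfies
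$$N^{2-d}Q_N\to\kappa_{11}(T_L-T_R).$$
The temperature profile $\mathbb E\,m_xv_x^2$ converges to $T_L+(T_R-T_L)u_1$ in $L^2(du)$, and uniformly if $d=1$.

Let $P_t=e^{t\nabla\cdot\kappa\nabla}$ on $\mathbb T^d$. Let $k_{\rm hom}$ be the usual homogenized matrix of the conductances $k$, and put $\bar\gamma=2\mathbf E[\gamma_0m_0]$.

**Theorem 3 (hydrodynamic limit).** On the torus, take any deterministic initial configurations whose energy profiles converge weakly to a finite measure $\mathfrak e_0$ without atoms. Fix $t>0$.

(a) If all $\nu_x\ge1/K$, the energy profile at time $N^2t$ converges weakly, in probability, to $P_t\mathfrak e_0$.

(b) Let $\nu\equiv0$. We allow a mean strain, replacing $\nabla q$ by $w_N=\xi_N+\nabla q$ with $\xi_N\in\mathbb R^d$. Suppose that initially $w_N\rightharpoonup\xi+\nabla\zeta_0$ in $L^2$. At time $N^2t$, the strain and the energy converge weakly, in probability, to $w=\xi+\nabla\zeta$ and $T+\frac12w\cdot k_{\rm hom}w$, where
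$$\bar\gamma\,\partial_t\zeta=\nabla\cdot k_{\rm hom}w,\qquad \partial_tT=\nabla\cdot\kappa\nabla T+\bar\gamma(\partial_t\zeta)^2 .$$
The initial values are $\zeta_0$ and $T_0=\mathfrak e_0-\frac12w(0)\cdot k_{\rm hom}w(0)$, and the equation for $T$ is understood in Duhamel form.

The null set does not depend on the initial data. By conditioning, Theorem 3 therefore covers all random initial data, independent of the flips, that satisfy its hypotheses in probability. The theorem is new even without disorder: it removes the moment hypothesis of [KOS2], holds at fixed times, and covers unpinned crystals and all dimensions.

The chain of [ES] has variables $X_x$, $x\in\mathbb Z/N\mathbb Z$, and flow $\dot X=AX$, where $A_{x,x+1}=-A_{x+1,x}=(m_xm_{x+1})^{-1/2}$ and all other entries vanish. Each $X_x$ flips at rate $\gamma>0$, and neighbours are exchanged at rate $\varrho\ge0$. Put $j_x=-2A_{x,x+1}X_xX_{x+1}$ and $\mathcal J=\sum j_x$. The Green–Kubo diffusivity $\mathsf D$ is the limit, as $N\to\infty$ and then $z\downarrow0$, of
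$$\mathsf D_N(z)=\varrho+\frac1{2N}\int_0^\infty e^{-zt}\,\mathbb E[\mathcal J(t)\mathcal J(0)]\,dt,$$
computed with standard Gaussian initial data.

**Theorem 4 (the Erignoux–Simon limit).** Let the $X_x(0)$ be independent centred Gaussians with variances $T_0(x/N)$, where $T_0$ is bounded and Riemann integrable. For each $t\geq 0$, the profile $X_x(N^2t)^2$ converges weakly, in probability, to $e^{t\mathsf D\partial_u^2}T_0$.

### 1.4 Method

The key idea comes from [BLL, §3]. If every site has a bath, the map $M$ from bath temperatures to kinetic temperatures is a reversible stochastic matrix, and $I-M$ dominates the discrete Laplacian. In [BLL] the domination is proved by diagonalizing the lattice.

We show that this structure survives disorder. Up to a small error, the current is $-\mathsf a\nabla\theta$, where $\theta$ is the temperature and $\mathsf a$ is a bounded, coercive, almost local operator. This reduces the problem to elliptic homogenization. The positivity of $M$ then upgrades $L^2$ convergence to uniform convergence, which allows arbitrary initial data.

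We also use the correspondence between flips and reservoirs [DVL], its time-dependent form [L], correctors and Tartar's oscillating test functions (see [JKO]), and Stampacchia's truncation method [St].

## 2. Equations for the second moments

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm and $\|\cdot\|$ for the operator norm. Put $|\cdot|_N=N^{-d/2}|\cdot|$ and $\langle\cdot,\cdot\rangle_N=N^{-d}\langle\cdot,\cdot\rangle$. Constants in $\lesssim$ may depend on $d$, $K$ and fixed data, but not on $N$ or $\omega$.

Set $p=\sqrt m\,v$, $r=(\sqrt k\,\nabla q,\sqrt\nu\,q)$ and $X=(r,p)$. The energy is $\frac12|X|^2$, and the Hamiltonian flow is $\dot X=AX$, where
$$A=\begin{pmatrix}0&D\\-D^T&0\end{pmatrix},\qquad Da=\big(\sqrt k\,\nabla(a/\sqrt m),\ \sqrt\nu\,a/\sqrt m\big).$$
Let $\Pi$ be the orthogonal projection onto $\mathcal X=\operatorname{Ran}D\oplus\mathbb R^\Lambda$. Let $\Pi_p$ project onto the $p$-coordinates, and let $\delta_x$ be the unit vector of $p_x$. A flip is the reflection $I-2\delta_x\delta_x^T$. On the torus, therefore, $X_t=O_{s,t}X_s$ for a random orthogonal matrix $O_{s,t}$.

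In the slab, redefine $\gamma_x=\gamma'_x+\beta_x$ on $\partial$. In both geometries set
$$\Gamma=\sum_x\gamma_x\delta_x\delta_x^T,\qquad B=-A+2\Gamma,\qquad U_t=e^{-tB}.$$
The mean of $X$ evolves by the contraction $U_t$. With $\Theta=I-2\Pi_p$ we have $U_t^T=\Theta U_t\Theta$. On matrices define
$$\mathcal BS=BS+SB^T,\qquad \mathcal R_\lambda S=(\lambda+\mathcal B)^{-1}S=\int_0^\infty e^{-\lambda t}U_tSU_t^T\,dt.$$

Define a diagonal matrix $H(f)$ and a symmetric matrix $Jw=J(w)$ by
$$\tfrac12\langle X,H(f)X\rangle=\sum_x f_xe_x,\qquad \langle X,J(w)X\rangle=\sum_b w_bj_b .$$
Explicitly, $J(w)=\frac12\begin{pmatrix}0&W\\W^T&0\end{pmatrix}$, where $(Wp)_b=-\frac12\sqrt{k_b}\,w_b(v_x+v_y)$ and the pinning rows of $W$ vanish. Local conservation of energy reads $H(f)A-AH(f)=2J\nabla f$. Hence
$$\mathcal BH(f)=4\Gamma H(f)+2J\nabla f,\qquad \mathcal B^*H(f)=4\Gamma H(f)-2J\nabla f.\tag{1}$$

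Write $\operatorname{diag}S=(\langle\delta_x,S\delta_x\rangle)_x$. If $S=\mathbb EXX^T$, then $\operatorname{diag}S$ is the kinetic temperature and $J^*S$ is the mean current. On the torus,
$$\dot S=LS:=-\mathcal BS+4\Gamma H(\operatorname{diag}S).\tag{2}$$
For every symmetric $S$,
$$-\langle S,LS\rangle=4\sum_x\gamma_x\big(|S\delta_x|^2-\langle\delta_x,S\delta_x\rangle^2\big)\gtrsim|S_{rp}|^2\gtrsim|J^*S|^2.\tag{3}$$

Suppose $(\lambda+\mathcal B)S=4\Gamma H(\theta)+G$. By (1),
$$S=H(\theta)-2\mathcal R_\lambda J\nabla\theta+\mathcal R_\lambda(G-\lambda H(\theta)).$$
Since $J^*H(\theta)=0$, we obtain the basic identity
$$J^*S=-\mathsf a_\lambda\nabla\theta+J^*\mathcal R_\lambda(G-\lambda H(\theta)),\qquad \mathsf a_\lambda:=2J^*\mathcal R_\lambda J.\tag{4}$$
If also $\theta=\operatorname{diag}S$, pairing the equation with $H(f)$ gives
$$2\langle\nabla f,J^*S\rangle=\langle H(f),\lambda S-G\rangle.\tag{5}$$

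## 3. Deterministic estimates

This section applies to both geometries and to every environment.

**Lemma 5.**

(a) If $X=(Da,p)$, then $t|U_tX|^2\le\int_0^\infty|U_sX|^2ds\lesssim|a|^2+|p|^2$.

(b) $\|U_t\Pi_p\|+\|\Pi_pU_t\|\lesssim t^{-1/2}$ and $\|BU_t\|\lesssim(1+t)^{-1}$.

(c) $|U_t\delta_x|\lesssim t^{-3/4}+(Nt)^{-1/2}$.

(d) $|\Pi_p(\lambda+B)^{-1}\delta_x|\lesssim\lambda^{1/4}$ for $N^{-2}\le\lambda\le1$.

*Proof.* (a) Write $U_tX=(Da(t),p(t))$ with $\dot a=p$. We have $\frac d{dt}|U_tX|^2=-4\sum\gamma_xp_x^2$, so $\int|p|^2\lesssim|X|^2$. The quantity $V=\langle a,p\rangle+\langle a,\gamma a\rangle$ satisfies $\dot V=|p|^2-|Da|^2$ and $V\ge-C|p|^2$. Integrating bounds $\int|Da|^2$. The first inequality follows from monotonicity.

(b) Take $a=0$ in (a), and transpose, to get the first bound. For any $X=(r,p)$, the $r$-component of $BX$ is $-Dp$. So (a) gives
$$|U_tBX|\lesssim t^{-1/2}(|\Pi_pX|+|BX|).$$
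In particular $\|BU_t\|\lesssim t^{-1/2}$. Replacing $X$ by $U_tX$ then gives $\|BU_{2t}\|\lesssim t^{-1}$.

(c) For $1\le\ell\le N$, choose a segment $I\ni x$ of $\ell$ sites in direction 1. Then $1_{\{x\}}-\ell^{-1}1_I$ is the divergence of a field bounded by 1 and supported on the bonds of $I$. Rescaling by the masses and spring constants gives
$$\delta_x=(0,a)+B(h,0),\qquad|a|\lesssim\ell^{-1/2},\quad|h|\lesssim\ell^{1/2}.\tag{6}$$
By (b), $|U_t\delta_x|\lesssim(t\ell)^{-1/2}+\ell^{1/2}/t$. For $t\ge1$ take $\ell=\min(N,\lceil\sqrt t\rceil)$. For $t<1$ the claim is trivial.

(d) Since $\langle X,(\lambda+B)X\rangle\gtrsim|\Pi_pX|^2$, we have $\|\Pi_p(\lambda+B)^{-1}\Pi_p\|\lesssim1$. Also,
$$\Pi_p(\lambda+B)^{-1}B(h,0)=-\lambda\Pi_p(\lambda+B)^{-1}(h,0),$$
which has norm $\lesssim\lambda^{1/2}|h|$ by (b). Use (6) with $\ell=\lfloor\lambda^{-1/2}\rfloor$. ∎

The analogue of the matrix of [BLL] is
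$$M_\lambda(x,y)=4\gamma_y\int_0^\infty e^{-\lambda t}\langle\delta_x,U_t\delta_y\rangle^2dt,\qquad0\le\lambda\le1.$$

**Lemma 6.** The kernel $\gamma_xM_\lambda(x,y)$ is symmetric, and $M_\lambda(x,y)\gtrsim1$ for neighbouring sites. Moreover,
$$0\le1-\sum_yM_\lambda(x,y)\lesssim\lambda,\qquad\sum_yM_\lambda(x,y)(g_y-g_x)^2\lesssim\|\nabla g\|_\infty^2 .$$

*Proof.* Symmetry follows from $U_t^T=\Theta U_t\Theta$. For neighbours,
$$\langle\delta_x,U_t\delta_y\rangle=\frac{k_bt^2}{2\sqrt{m_xm_y}}+O(t^3).$$
Integration by parts gives $\sum_yM_\lambda(x,y)=1-\lambda\int e^{-\lambda t}|U_t\delta_x|^2dt$, and Lemma 5(a) bounds the integral.

For the last estimate it suffices to take $\lambda=0$. Put $h=(g-g_x)^2$, $l=\|\nabla g\|_\infty$, $X=U_t\delta_x$ and $V=\sum_yM_0(x,y)h_y$. The function $\langle X,H(h)X\rangle$ vanishes at $t=0$ and $t=\infty$. By (1), therefore, $V=2\int\langle X,J(\nabla h)X\rangle dt$. On a bond containing $y$ we have $|\nabla h|\le2l\sqrt{h_y}+l^2$. Cauchy–Schwarz and Lemma 5(a) give $V\lesssim l\sqrt V+l^2$. ∎

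**Proposition 7.** Let $N^{-2}\le\lambda\le\mu\le1$. Then $\mathsf a_\lambda$ is symmetric, and
$$\|\mathcal R_\lambda J\|+\|J^*\mathcal R_\lambda\|\lesssim\lambda^{-1/4},\qquad\|\mathsf a_\lambda-\mathsf a_\mu\|\lesssim\mu^{1/2},\qquad c\le\mathsf a_\lambda\le C,$$
where $c,C>0$ depend only on $d$ and $K$.

*Proof.* We have $J(w)=\Pi_pJ(w)+(\Pi_pJ(w))^T$. The column of $\Pi_pJ(w)$ indexed by a bond $b$ is $w_b$ times a bounded combination of $\delta_x$ and $\delta_y$. The other columns vanish. Hence
$$|U_tJ(w)U_t^T|\lesssim|w|\max_x|U_t\delta_x|.$$
By Lemma 5(c), $\|\mathcal R_\lambda J\|\lesssim\lambda^{-1/4}+(N\lambda)^{-1/2}\lesssim\lambda^{-1/4}$.

Conjugation by $\Theta$ turns $\mathcal R_\lambda$ into $\mathcal R_\lambda^*$ and $J$ into $-J$. This gives the bound on $J^*\mathcal R_\lambda$ and the symmetry of $\mathsf a_\lambda$. Next, $\partial_\lambda\mathsf a_\lambda=-2J^*\mathcal R_\lambda^2J$ has norm $\lesssim\lambda^{-1/2}$. Integrating proves the second estimate. Since $\|\mathsf a_1\|\lesssim1$, it also proves the upper bound.

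For the lower bound put $Y=\mathcal R_\lambda Jw$. Then
$$\tfrac12\langle w,\mathsf a_\lambda w\rangle=\lambda|Y|^2+4\operatorname{tr}(Y\Gamma Y)\gtrsim|\Pi_pY|^2 .$$
We use a local variant of the test functions in [B, DVL]. Let $V$ be the antisymmetric matrix with $V_{xy}=w_b$ for each bond $b$ from $x$ to $y$, and zero entries for non-neighbours. Put
$$Z=\begin{pmatrix}0&DV\\(DV)^T&0\end{pmatrix}.$$
Since $(D^TW)_{xy}=-(D^TW)_{yx}=k_bw_b/(2\sqrt{m_xm_y})$,
$$\langle Z,Jw\rangle=\sum_b\frac{k_bw_b^2}{\sqrt{m_xm_y}}\gtrsim|w|^2.$$
The $rr$-block of $(\lambda+\mathcal B^*)Z$ is $D(V+V^T)D^T=0$. Therefore
$$|w|^2\lesssim\langle(\lambda+\mathcal B^*)Z,Y\rangle\lesssim|w|\,|\Pi_pY|,$$
which proves the lower bound. ∎

## 4. Homogenization

A family $\mathsf b_N(\omega)$ of operators on bond fields is a *local kernel* if there are $R<\infty$ and bounded measurable $d\times d$ matrices $\mathsf b(y,\cdot)$, zero for $|y|>R$, with the following property. The $(x,x+y)$ block of $\mathsf b_N$ is $\mathsf b(y,\tau_x\omega)$ whenever one of the two sites is farther than $R$ from $\mathbb Z^d\setminus\Lambda$.

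Fix local kernels $\mathsf b^n$, numbers $\varepsilon_n\to0$ and constants $c,C>0$. Call a sequence of operators $\mathsf a_N$ *admissible* at $\omega$ if
$$\langle w,\mathsf a_Nw\rangle\ge c|w|^2,\qquad\|\mathsf a_N\|\le C,\qquad\limsup_N\|\mathsf a_N-\mathsf b_N^n\|\le\varepsilon_n\ \text{ for all }n.$$

**Proposition 8.** Suppose admissible sequences exist almost surely. There is a deterministic matrix $\kappa$ with $\xi\cdot\kappa\xi\ge c|\xi|^2$, symmetric if the $\mathsf a_N$ are, such that the following holds for almost every $\omega$ and every admissible sequence. If

* $w_N=\xi_N+\nabla f_N$ is bounded in $L^2$, where $\xi_N\in\mathbb R^d$,
* $|\sigma_N-\mathsf a_Nw_N|_N\to0$, and
* $\nabla^*\sigma_N\to0$ in $L^2_{\rm loc}((0,1)^d)$,

then $\sigma_N-\kappa w_N\rightharpoonup0$ in $L^2$.

*Proof.* A local kernel acts on square-integrable vector functions of $\omega$ by $\hat{\mathsf b}\phi(\omega)=\sum_y\mathsf b(y,\omega)\phi(\tau_y\omega)$. For $g\in C_c^\infty((0,1)^d)$ and bounded $\phi$, put $[g\phi](x)=g(x/N)\phi(\tau_x\omega)$. Then $\mathsf b_N[g\phi]=[g\,\hat{\mathsf b}\phi]+O(1/N)$, and likewise for adjoints.

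Testing admissibility on such fields and using the ergodic theorem gives $\|\hat{\mathsf b}^n-\hat{\mathsf b}^{n'}\|\le\varepsilon_n+\varepsilon_{n'}$. The same test shows that the norm limit $\hat{\mathsf a}$ inherits the bounds $c,C$, and symmetry when it holds.

Let $\nabla_i\phi=\phi\circ\tau_{\hat e_i}-\phi$. Let $\mathcal P$ be the $L^2$ closure of the gradients of bounded functions. Let $\mathcal S$ be the closure of the fields $(\operatorname{div}\Psi)_i=\sum_l\nabla_l^*\Psi_{il}$, with $\Psi$ bounded and antisymmetric. Then
$$L^2=\mathbb R^d\oplus\mathcal P\oplus\mathcal S.$$
Indeed, the summands are orthogonal. A field orthogonal to $\mathcal P$ and $\mathcal S$ has zero divergence and curl, so its components are harmonic, and hence constant by ergodicity.

For $\eta\in\mathbb R^d$, Lax–Milgram gives $\chi_\eta\in\mathcal P$ with $\hat{\mathsf a}^*(\eta+\chi_\eta)\perp\mathcal P$. Define $\kappa^T\eta=\mathbf E\,\hat{\mathsf a}^*(\eta+\chi_\eta)$. Coercivity and symmetry follow from
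$$\xi\cdot\kappa^T\eta=\mathbf E[(\xi+\chi_\xi)\cdot\hat{\mathsf a}^*(\eta+\chi_\eta)].$$

Given $\varepsilon>0$, choose $n$ with $\varepsilon_n\le\varepsilon$, and bounded $\phi,\Psi$, such that
$$\|(\hat{\mathsf b}^n)^*(\eta+\nabla\phi)-\kappa^T\eta-\operatorname{div}\Psi\|_{L^2}\le\varepsilon .$$
Countably many such choices suffice, and they determine the null set.

We have $[g\nabla\phi]=\nabla[g\phi]+O(1/N)$, so $\langle\sigma_N,[g\nabla\phi]\rangle_N\to0$. Similarly $\langle w_N,[g\operatorname{div}\Psi]\rangle_N\to0$, because $w_N$ has zero curl. By the ergodic theorem,
$$\begin{aligned}\langle\sigma_N,g\eta\rangle_N&=\langle w_N,\mathsf a_N^*[g(\eta+\nabla\phi)]\rangle_N+o(1)\\&=\langle w_N,g\,\kappa^T\eta\rangle_N+O(\varepsilon)+o(1).\end{aligned}$$
Let $\varepsilon\to0$, and use the density of the test fields in $L^2$. ∎

**Definition of $\kappa$.** In $\mathcal R_{1/n}=\int_0^\infty e^{-t/n}e^{-t\mathcal B}dt$, truncate the integral and the exponential series. This gives a polynomial $\pi_n$, depending only on $n,d,K$, with $\|\mathcal R_{1/n}-\pi_n(\mathcal B)\|\le n^{-1/2}$. The operators $\mathsf b^n=2J^*\pi_n(\mathcal B)J$ are local kernels, with the same bulk coefficients in both geometries.

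By Proposition 7, $\mathsf a_{\lambda_N}$ is admissible whenever $N^{-2}\le\lambda_N\to0$. From now on, $\kappa$ is the resulting matrix. Applying Proposition 8 to multiplication by $k$ gives $k_{\rm hom}$.

We will also use the discrete Rellich theorem. If $|f_N|_N+|N\nabla f_N|_N\lesssim1$, then along a subsequence $f_N\to f\in H^1$ in $L^2$ and $N\nabla f_N\rightharpoonup\nabla f$. Periodic and zero boundary conditions pass to the limit.

## 5. Proof of Theorem 1

It suffices to show that $\kappa_N(z)\to\kappa$ along every sequence $z=z_N\to0$ with $z_N\ge N^{-2}$. Fix $\xi\in\mathbb R^d$, viewed as a constant bond field, and put
$$S=\int_0^\infty e^{-zt}\,\mathbb E\big[X_tX_t^T\langle X_0,J(\xi)X_0\rangle\big]dt,\qquad\theta=\operatorname{diag}S .$$
The spatial average of $J^*S$ is $\kappa_N(z)\xi$. Since $X_0$ is Gaussian with covariance $\Pi$, Wick's rule gives $(z-L)S=G:=2\Pi J(\xi)\Pi$. Pairing with $S=\Pi S\Pi$ and using (3), we get
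$$z|S|_N^2+|J^*S|_N^2\lesssim1 .$$
As $\langle H(f),G\rangle=0$, equation (5) gives $|\nabla^*J^*S|_N\lesssim z^{1/2}$.

Put $\Pi^\perp=I-\Pi$. Its range lies in the $r$-coordinates, and $B\Pi^\perp=0$. Hence
$$G=2J(\xi)-2J(\xi)\Pi^\perp-2\Pi^\perp J(\xi),\qquad\mathcal R_z(J(\xi)\Pi^\perp)=(z+B)^{-1}\Pi_pJ(\xi)\Pi^\perp .$$
The operator $J^*$ sees only the $pr$-block of the last matrix. By Lemma 5(d), this block is $O(z^{1/4})$ in $|\cdot|_N$. The transposed term contributes equally. Also $z|J^*\mathcal R_zH(\theta)|_N\lesssim z^{3/4}|\theta|_N\lesssim z^{1/4}$. Thus (4) becomes
$$J^*S=\mathsf a_z(\xi-\nabla\theta)+O(z^{1/4})\quad\text{in }L^2 .$$
By coercivity, $\xi-\nabla\theta$ is bounded in $L^2$. Its average is $\xi$, so Proposition 8 gives $\kappa_N(z)\xi\to\kappa\xi$. ∎

## 6. Proof of Theorem 2

Let $S=\Pi S\Pi$ be a stationary second-moment matrix, and put $T=\operatorname{diag}S$. In both versions of the model,
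$$\mathcal BS=4\Gamma H(\theta),\qquad\theta=\alpha T+(1-\alpha)T^\partial,\tag{7}$$
where $\alpha_x=1$ off $\partial$ and $\alpha_x=\gamma'_x/\gamma_x<1$ on $\partial$.

By Lemma 5(a), $U_t$ is stable on $\mathcal X$. So $S=4\int U_t\Gamma H(\theta)U_t^Tdt$ and $T=M_0\theta$. By Lemma 6, $M_0$ is stochastic and irreducible. As in [BLL], the equation $\theta=\alpha M_0\theta+(1-\alpha)T^\partial$ therefore has a unique solution, whose values lie between $T_L$ and $T_R$. Since $4\int U_t\Gamma U_t^Tdt=\Pi$, we obtain $0\le S\le\max(T_L,T_R)\Pi$.

The centred Gaussian law with this covariance is stationary for the self-consistent model. For flips, the evolution of second moments preserves the matrix order. Starting from $X=0$, these moments stay below $S$, and the Krylov–Bogoliubov argument gives a stationary law with finite second moments.

Put $\mathsf j=J^*S$. Pairing (7) with $H(f)$ gives
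$$\langle\nabla f,\mathsf j\rangle=2\sum_{x\in\partial}\beta_xf_x(T_x-T^\partial_x).\tag{8}$$
In particular $\nabla^*\mathsf j=0$ off $\partial$. Now add $\lambda S$ to both sides of (7), with $\lambda=N^{-2}$. By (4) with $G=\lambda S$, and Proposition 7,
$$\mathsf j=-\mathsf a_\lambda\nabla\theta+\rho,\qquad|\rho|_N\lesssim N^{-3/2}.$$

Let $\ell$ be the affine function of $x_1$ that equals $T^\partial$ on $\partial$, and take $f=\theta-\ell$. On $\partial$ we have $f=\alpha(T-T^\partial)$, so (8) yields
$$\langle\nabla f,\mathsf a_\lambda\nabla f\rangle+2\sum_\partial\beta_xf_x^2\le\langle\nabla f,\rho-\mathsf a_\lambda\nabla\ell\rangle .$$
Hence $|\nabla f|^2+\sum_\partial f_x^2\lesssim N^{d-2}$. Setting $f$ to zero on $\partial$ preserves this bound. Along a subsequence, therefore, $\theta\to\theta_\infty$ and $N\nabla\theta\rightharpoonup\nabla\theta_\infty$. The limit is laterally periodic and has boundary values $T_L,T_R$.

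Proposition 8 gives $N\mathsf j\rightharpoonup-\kappa\nabla\theta_\infty$, and (8) gives $\nabla\cdot\kappa\nabla\theta_\infty=0$. The unique solution is the linear profile, so the whole sequence converges. Averaging over cross-sections,
$$N^{2-d}Q_N=\frac N{N-1}\langle N\mathsf j,\hat e_1\rangle_N\to\kappa_{11}(T_L-T_R).$$

Finally, $T$ is bounded and equals $\theta$ off $\partial$. If $d=1$, then $|\theta_x-\theta_y|\lesssim(|x-y|/N)^{1/2}$, and (8) gives $|T-T^\partial|\lesssim|Q_N|$ on $\partial$. So the convergence is uniform. ∎

## 7. Proof of Theorem 3

We first follow the energy of a single excited site. We then write a general trajectory as its mean plus a stochastic integral of such excitations.

### 7.1 Equipartition

**Lemma 9.** Suppose $S=\Pi S\Pi$ is symmetric, $\|S\|\lesssim1$ and $|DS_{pp}-S_{rr}D|_N\to0$. Then, for smooth $g$,
$$\langle H(g),S\rangle_N-2\langle g,\operatorname{diag}S\rangle_N\to0.$$

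*Proof.* Let $\Phi=D^TD$ and $\Phi_\varepsilon^{-1}=\Phi^{-1}1_{\{\Phi\ge\varepsilon\}}$. By min–max comparison with the lattice Laplacian, $\Phi$ has $O((\sqrt\varepsilon+N^{-1})N^d)$ eigenvalues below $\varepsilon$. This bounds the ranks of $S_{rr}(I-D\Phi_\varepsilon^{-1}D^T)$ and $I-\Phi_\varepsilon^{-1}\Phi$.

The block $H_r=H(g)_{rr}$ satisfies $\|H_rD-Dg\|\lesssim1/N$. Thus, with errors $O(\sqrt\varepsilon N^d)+o(N^d)$,
$$\operatorname{tr}(H_rS_{rr})\approx\operatorname{tr}(H_rS_{rr}D\Phi_\varepsilon^{-1}D^T)\approx\operatorname{tr}(DgS_{pp}\Phi_\varepsilon^{-1}D^T)\approx\operatorname{tr}(gS_{pp}).$$
Let $N\to\infty$ and then $\varepsilon\to0$. ∎

### 7.2 A single excited site

**Proposition 10.** Let $X_0=\delta_x$ and $f\in C(\mathbb T^d)$. Then
$$\mathbb E\langle X_{N^2t},H(f)X_{N^2t}\rangle-P_tf(x/N)\to0,$$
uniformly in $x\in\Lambda$ and in $t$ in any bounded interval $[0,t_0]$.

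*Proof.* Since $\|H(f)\|\le\|f\|_\infty$, we may assume that $f$ is a real Fourier mode, with $-\nabla\cdot\kappa\nabla f=\mu f$. Put
$$\lambda=N^{-2},\quad G=\lambda(1+\mu)\Pi H(f)\Pi,\quad S=(\lambda-L)^{-1}G,\quad\theta=\operatorname{diag}S.$$
The semigroup $e^{tL}$ is an average of orthogonal conjugations, so $\|S\|\lesssim1$.

*Step 1: $\theta\to f$ in $L^2$.* By (3), $|S_{rp}|_N+|J^*S|_N\lesssim1/N$. By (4), $J^*S=-\mathsf a_\lambda\nabla\theta+O(N^{-3/2})$, so $|N\nabla\theta|_N\lesssim1$. By (5), $|N\nabla^*J^*S|_N\lesssim1/N$. Along a subsequence $\theta\to\theta_\infty$, and Proposition 8 gives $NJ^*S\rightharpoonup-\kappa\nabla\theta_\infty$.

The $rp$-block of the equation for $S$ is $DS_{pp}-S_{rr}D=S_{rp}(\lambda+2\gamma)$. So Lemma 9 applies to $S$. It also applies to $\Pi H(f)\Pi$, because $\|H(f)_{rr}D-Df\|\lesssim1/N$. Multiplying (5) by $N^{2-d}$ and passing to the limit gives
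$$\theta_\infty-\nabla\cdot\kappa\nabla\theta_\infty=(1+\mu)f .$$
Hence $\theta_\infty=f$.

*Step 2: the convergence is uniform.* Take the diagonal of $S=\mathcal R_\lambda(4\Gamma H(\theta)+G)$. Lemma 5(a) gives $\theta=M_\lambda\theta+O(\lambda)$ uniformly. With $c_{xy}=\gamma_xM_\lambda(x,y)$, Lemma 6 then gives
$$\sum_yc_{xy}(\theta_x-\theta_y)=O(N^{-2}).$$

Let $\mathcal E(g,h)=\frac12N^{2-d}\sum_{x,y} c_{xy}(g_x-g_y)(h_x-h_y)$. For $l>0$ put $\phi=(\theta-f-l)_+$, and let $\alpha(l)$ be the fraction of sites where $\phi>0$. As $\phi$ is bounded, $|\mathcal E(\theta,\phi)|\lesssim\alpha(l)$. The last estimate of Lemma 6 gives $|\mathcal E(f,\phi)|\lesssim(\alpha(l)\mathcal E(\phi,\phi))^{1/2}$. Since $\mathcal E(\phi,\phi)\le\mathcal E(\theta-f,\phi)$, we conclude that
$$|N\nabla\phi|_N^2\lesssim\mathcal E(\phi,\phi)\lesssim\alpha(l).$$
The discrete Sobolev inequality, with some exponent $s>2$, now yields
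$$\alpha(l')\lesssim(l'-l)^{-s}\alpha(l)^{s/2}\qquad(l'>l).$$
Iterating along $l_n=l(2-2^{-n})$ shows that $\alpha(2l)=0$ once $\alpha(l)$ is below a threshold independent of $N$. By Step 1, this happens for large $N$. The same argument applies to $f-\theta$.

*Step 3: comparison of observables.* The matrix $F=\Theta S\Theta$ satisfies $(\lambda-L^*)F=G$ and $\operatorname{diag}F=\theta$. Put
$$\Delta(s)=\max_y|\langle U_s\delta_y,(F-H(f))U_s\delta_y\rangle| .$$
By Lemma 5(c), $\Delta(s)\lesssim(1+s)^{-3/2}$ for $s\le t_0N^2$.

We claim that $\Delta\to0$ uniformly on bounded intervals. Since $B$ has finite range, $\langle U_s\delta_y,(H(f)-f_y)U_s\delta_y\rangle=O(1/N)$ on such intervals. Moreover,
$$F-f_y\Pi=\mathcal R_\lambda^*\big(4\Gamma H(\theta-f_y)+G-\lambda f_y\Pi\big),$$
so
$$|\langle U_s\delta_y,(F-f_y)U_s\delta_y\rangle|\le e^{\lambda s}\Big(\sum_{y'}M_\lambda(y,y')|\theta_{y'}-f_y|+C\lambda\Big).$$
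The right side tends to zero by Step 2 and Lemma 6. This proves the claim.

Duhamel's formula for (2) reads
$$\mathbb EX_\tau X_\tau^T=U_\tau\delta_x\delta_x^TU_\tau^T+4\int_0^\tau\sum_y\gamma_y\,\mathbb E[p_y(\tau-s)^2]\,U_s\delta_y\delta_y^TU_s^T\,ds .$$
Since $\sum_yp_y^2\le1$, we get, uniformly in $x$ and $\tau\le t_0N^2$,
$$|\mathbb E\langle X_\tau,(F-H(f))X_\tau\rangle|\lesssim\Delta(\tau)+\int_0^\tau\Delta(s)\,ds\to0 .$$

*Step 4.* The function $g(t)=\mathbb E\langle X_{N^2t},FX_{N^2t}\rangle$ satisfies
$$g'=g-(1+\mu)\mathbb E\langle X_{N^2t},H(f)X_{N^2t}\rangle=-\mu g+o(1),$$
with $g(0)=f(x/N)+o(1)$. Solving this equation and using Step 3 once more proves the proposition. ∎

### 7.3 Fluctuations

**Lemma 11.** Let $O=O_{0,\tau}$ be the propagator of an antisymmetric linear flow, interrupted by hyperplane reflections at independent Poisson times. For symmetric $H$ and $G\ge0$,
$$\operatorname{Var}\operatorname{tr}(O^THOG)\le2\|H\|^2\|G\|\operatorname{tr}G .$$

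*Proof.* Put $F_s=\mathbb E[O_{s,\tau}^THO_{s,\tau}]$. Then $O_{0,s}^TF_sO_{0,s}$ is a symmetric matrix martingale of finite variation, with terminal value $O^THO$. Its jumps $\Delta$ therefore satisfy $\mathbb E\sum\Delta^2\le\|H\|^2I$.

Each jump is conjugate to $RF_sR-F_s$ for a reflection $R$, so it has rank at most two. Thus
$$(\operatorname{tr}\Delta G)^2\le2|G^{1/2}\Delta G^{1/2}|^2\le2\|G\|\operatorname{tr}(\Delta^2G).$$
Sum over the jumps and take expectations. ∎

Now take $X_0$ as in Theorem 3, so that $|X_0|^2\lesssim N^d$. Put $\tau=N^2t$ and $\bar X_s=U_sX_0=(\bar r,\bar p)$. Let $\tilde{\mathcal N}_x$ be the compensated Poisson process of flips at $x$. Subtracting the equation for $\bar X$ from that for $X$ gives
$$Z:=X_\tau-\bar X_\tau=-2\sum_x\int_0^\tau\bar p_x(s)\,O_{s,\tau}\delta_x\,d\tilde{\mathcal N}_x(s).\tag{9}$$
The matrix $O_{s,\tau}$ depends only on the flips in $(s,\tau]$. Hence the same integral over $[\tau-u,\tau]$, which we call $Z_u$, is a martingale in the reversed time $u$. It satisfies
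$$\mathbb E|Z_u|^2\le4\int_0^\tau\sum_x\gamma_x\bar p_x^2\,ds\le|X_0|^2.$$

Put $\Sigma=\int_0^\tau\max_x\bar p_x(s)^2ds$. We claim that $\Sigma=o(N^d)$. Lemma 5(c) gives $|\bar p_x(s)|\lesssim s^{-3/4}|X_0|$ for $s\le\tau$. Also $\|\bar X_s\|_\infty\le e^{Cs}\|X_0\|_\infty$. So for any fixed $R\geq1$,
$$\Sigma\lesssim e^{2CR}\|X_0\|_\infty^2+R^{-1/2}|X_0|^2 .$$
Since $\mathfrak e_0$ has no atoms, $\|X_0\|_\infty^2=o(N^d)$. The claim follows.

Let $H=H(f)$ and $h_x(s)=\langle O_{s,\tau}\delta_x,HO_{s,\tau}\delta_x\rangle$. Itô's formula in reversed time gives
$$\langle Z,HZ\rangle=2\int\langle HZ_{u-},dZ_u\rangle+4\sum_x\int\bar p_x^2h_x\,d\tilde{\mathcal N}_x+4\int\sum_x\gamma_x\bar p_x^2h_x\,ds.\tag{10}$$
We bound the variance of each term.

* The vectors $O_{s,\tau}\delta_x$ are orthonormal, so the first term has variance $\lesssim\Sigma|X_0|^2$.
* The second has variance $\lesssim\int\sum_x\bar p_x^4\le\Sigma|X_0|^2$.
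* For the third, apply Lemma 11 at each $s$ with $G=\Gamma H(\bar p(s)^2)$. Its standard deviation is $\lesssim\int\|\bar p\|_\infty|\bar p|\,ds\lesssim\Sigma^{1/2}|X_0|$.

Equation (9) also gives $\mathbb E\langle a,Z\rangle^2\lesssim\Sigma|a|^2$ for deterministic $a$. This controls the cross term $\langle H\bar X_\tau,Z\rangle$ and the fluctuations of the strain. We conclude that the energy and strain profiles, tested against continuous functions, have variances $\lesssim N^{-d}\Sigma\to0$.

It remains to find their means. Let $\mathfrak m_N$ be the measure on $[0,t]\times\mathbb T^d$ with density $2N^2\gamma_x\bar p_x(N^2s)^2$. Its mass is bounded. By (10) and Proposition 10,
$$\mathbb E\langle f,e(X_\tau)\rangle_N=\langle f,e(\bar X_\tau)\rangle_N+\int P_{t-s}f(u)\,\mathfrak m_N(ds,du)+o(1).\tag{11}$$

### 7.4 The mean motion

By (1),
$$\frac d{ds}\langle f,e(\bar X_s)\rangle=-2\sum_x\gamma_xf_x\bar p_x^2+\langle\bar X_s,J(\nabla f)\bar X_s\rangle .$$
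For smooth $f$, the last term is $O(N^{-1}|X_0||\bar p|)$. Cauchy–Schwarz therefore gives
$$\int_{s\le\varepsilon}f\,d\mathfrak m_N=\langle f,e(X_0)-e(\bar X_{N^2\varepsilon})\rangle_N+O(\sqrt\varepsilon).\tag{12}$$

*Pinned case.* Here $|a|\lesssim|Da|$, so Lemma 5(a) gives $|\bar X_{N^2\varepsilon}|_N\to0$ for every $\varepsilon>0$. Thus the mass of $\mathfrak m_N$ after time $\varepsilon$ tends to zero. By (12), $\mathfrak m_N$ converges to $\mathfrak e_0$ placed at time zero. Part (a) follows from (11).

*Unpinned case.* Let $\bar q$ be the mean displacement, normalized to have zero spatial average initially. Normalize $\zeta_0$ likewise. Put
$$\zeta_N(s)=\bar q(N^2s)/N,\qquad\bar w_N=\xi_N+N\nabla\zeta_N.$$
Then $\mathfrak m_N$ has density $2\gamma m(\partial_s\zeta_N)^2$, and
$$N^{-2}m\,\partial_s^2\zeta_N+2\gamma m\,\partial_s\zeta_N=-N\nabla^*(k\bar w_N).\tag{13}$$
The energy identity bounds $\bar w_N$ in $L^\infty_sL^2$ and $\partial_s\zeta_N$ in $L^2_sL^2$. Along a subsequence, therefore, $\zeta_N\to\zeta$ in $C_sL^2$, with $\zeta(0)=\zeta_0$. Moreover $\bar w_N(s)\rightharpoonup w(s)=\xi+\nabla\zeta(s)$ for every $s$.

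Fix $s>0$. Lemma 5(b) gives $|\bar p|_N+|\nabla^*k\bar w_N|_N\lesssim(N\sqrt s)^{-1}$. Proposition 8 then gives $k\bar w_N\rightharpoonup k_{\rm hom}w$. By the ergodic theorem, $2\gamma m\zeta_N\rightharpoonup\bar\gamma\zeta$. Hence (13) passes to the limit
$$\bar\gamma\,\partial_s\zeta=\nabla\cdot k_{\rm hom}w.$$
This equation has a unique solution, so the whole sequence converges.

Next, sum by parts in $\langle f(\xi_N+N\nabla\zeta_N),k\bar w_N\rangle_N$. Since $\zeta_N$ converges strongly and $N\nabla^*k\bar w_N$ is bounded in $L^2$, each resulting term converges. We obtain
$$\langle f,e(\bar X_{N^2s})\rangle_N\to\tfrac12\int f\,w(s)\cdot k_{\rm hom}w(s)\qquad(s>0).\tag{14}$$

Compare the discrete and limiting energy identities on $[\varepsilon,t]$, using (14) with $f=1$. This shows that the mass of $\mathfrak m_N$ on that interval tends to $\bar\gamma\iint(\partial_s\zeta)^2$. Also $2\gamma m\,\partial_s\zeta_N\rightharpoonup\bar\gamma\,\partial_s\zeta$. Expanding the square, we get for every continuous $\psi$
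$$\int_\varepsilon^t\langle2\gamma m,(\partial_s\zeta_N-\psi)^2\rangle_N\,ds\to\bar\gamma\int_\varepsilon^t\!\!\int(\partial_s\zeta-\psi)^2 .$$
Taking $\psi$ close to $\partial_s\zeta$ in $L^2$ shows that $\mathfrak m_N\rightharpoonup\bar\gamma(\partial_s\zeta)^2$ on $[\varepsilon,t]\times\mathbb T^d$.

Finally, $w(\varepsilon)\to w(0)$ in $L^2$ as $\varepsilon\to0$. By (12) and (14), the remaining mass of $\mathfrak m_N$ converges to $T_0$ placed at time zero. The right side of (11) therefore tends to
$$\int f\Big(\tfrac12w(t)\cdot k_{\rm hom}w(t)+P_tT_0+\bar\gamma\int_0^tP_{t-s}(\partial_s\zeta)^2ds\Big).$$
This proves (b). ∎

## 8. Proof of Theorem 4

In this section $L$ is the generator of the second moments of the chain of [ES], and $\langle X,J(w)X\rangle=\sum w_xj_x$. We identify functions with diagonal matrices, so that $fA-Af=J\nabla f$. Write a symmetric matrix as $S=\theta+Y$, where $Y$ has zero diagonal. A direct computation gives
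$$LS=\nabla^*(J^*Y-\varrho\nabla\theta)-J\nabla\theta-\mathcal GY .$$
Here $-\mathcal GY$ is the off-diagonal part of $LY$. The operator $\mathcal G$ is bounded and has finite range. The flow is antisymmetric and the exchanges are dissipative, so the flips give $\langle Y,\mathcal GY\rangle\ge4\gamma|Y|^2$.

For $0\le z\le1$ put
$$\mathsf a_z=\varrho+J^*(z+\mathcal G)^{-1}J .$$
This operator is bounded. It is coercive because
$$\langle w,\mathsf a_zw\rangle\ge4\gamma|(z+\mathcal G)^{-1}Jw|^2\gtrsim|w|^2.$$
Moreover $\|\mathsf a_z-\mathsf a_0\|\lesssim z$, and $\mathcal G^{-1}$ is uniformly approximated by polynomials in $\mathcal G$. Proposition 8 therefore applies to $\mathsf a_{z_N}$ whenever $z_N\to0$, and gives a number $\kappa>0$.

*Identification of $\kappa$.* Solve $(z-L)S=J(1)$. Eliminating $Y$ gives
$$z\theta=\nabla^*\sigma,\qquad\sigma=\mathsf a_z(1-\nabla\theta)=\varrho(1-\nabla\theta)+J^*Y .$$
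Testing with $\theta$ gives $z|\theta|_N^2+|\nabla\theta|_N^2\lesssim1$, so $|\nabla^*\sigma|_N\lesssim\sqrt z$. By Wick's rule, the average of $\sigma$ is $\mathsf D_N(z)$. Proposition 8 gives $\mathsf D_N(z_N)\to\kappa$ for every $z_N\to0$. Thus $\kappa=\mathsf D$.

*The mean profile.* Let $f$ be a Fourier mode with $-\mathsf Df''=\mu f$. Solve $(1-N^2L)S=(1+\mu)f$. With $z=N^{-2}$, this reads
$$\theta+N^2\nabla^*\mathsf a_z\nabla\theta=(1+\mu)f,\qquad Y=-(z+\mathcal G)^{-1}J\nabla\theta .$$
Testing with $\theta$ gives $|\theta|_N+|N\nabla\theta|_N\lesssim1$. Rellich's theorem and Proposition 8 give $\theta\to f$, and hence $|S-f|_N\to0$.

Now $N^2LS+\mu S=(1+\mu)(S-f)$, and $e^{tL}$ is a Hilbert–Schmidt contraction. Therefore
$$|e^{N^2tL}f-e^{-\mu t}f|_N\to0 .$$
Approximating $T_0$ in $L^2$ by trigonometric polynomials proves convergence of the mean profile.

*Fluctuations.* Conditionally on the noise, $X(N^2t)$ is Gaussian with covariance $OT_0O^T$. For a bounded test function $g$, the conditional variance of $\sum_x g(x/N)X_x^2$ is thus $O(N)$. Flips and exchanges are both hyperplane reflections, so by Lemma 11 the conditional mean also has variance $O(N)$. The normalized sum has variance $O(1/N)$, which proves the theorem. ∎
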